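\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{The Stefan Problem with Generic Boundary Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The singular set of the free boundary in the one-phase Stefan problem in $\R^n$ can have dimension $n-1$, and the singular times are known to form a null set when $n\le4$. In this paper we show that large singular sets are unstable. In every dimension, and for almost every boundary temperature, the singular set is locally finite in space-time. We perturb the boundary temperature so as to excite the unstable Hermite modes at a singular point, and deduce that generically all singular points are nondegenerate. We also show that every nondegenerate singular point is isolated.
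\end{abstract}
\maketitle

\section{Introduction}

We study a family of solutions of the one-phase Stefan problem, parametrized by the temperature on the wall of the container. The container is a bounded smooth domain $\Omega\subset\R^n$, $n\ge2$. Initially the ice occupies a compact set $E\subset\Omega$ and the water has a bounded temperature $\theta_0\ge0$. We assume that every component of $\Omega\setminus E$ reaches $\partial\Omega$. Fix $T>0$ and $0\le\ell\le\infty$. Let $\cX=C^\ell(\partial\Omega\times[0,T])$, and let $\cX_+$ be the open set of positive functions in $\cX$. For a boundary temperature $g\in\cX_+$, the time integral $u=u_g$ of the temperature solves
\begin{equation}\tag{SP}\label{SP}
\begin{gathered}
u\ge0,\qquad \cH u\ge f,\qquad u\,(\cH u-f)=0\quad\text{in }\Omega\times(0,T),\\
u(\cdot,0)=0,\qquad u(x,t)=\int_0^tg(x,s)\,ds\quad\text{for }x\in\partial\Omega .
\end{gathered}
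\end{equation}
Here $\cH=\partial_t-\Delta$, $f=\theta_0$ on $\Omega\setminus E$, and $f=-1$ on $E$. The temperature is $\theta=u_t$, the water is $D=\{u>0\}$, and the ice is $\{u=0\}$. In $\operatorname{int}E\times(0,T)$ the equation reads
\begin{equation}\label{eq:obst}
\cH u=-\chi_{\{u>0\}},\qquad u\ge0 .
\end{equation}

Caffarelli \cite{C} showed that in this region the free boundary $\partial D$ splits into a relatively open regular part, which is smooth \cite{KN}, and a singular part $\Sigma_g$. At a singular point the blow-up of $u$ belongs to
\[
\cP=\{\tfrac12\,x\cdot Bx \;:\; B\ge0,\ \operatorname{tr}B=1\}.
\]
The singular set can be large. A spherical shell of ice which is heated radially from both sides disappears along a whole sphere. Figalli, Ros-Oton and Serra \cite{FRS2} proved that $\Sigma_g$ always has parabolic Hausdorff dimension at most $n-1$. They also proved that the set of singular times has dimension $0$ if $n=2$, and dimension at most $\frac12$ if $n=3$. Colombo \cite{Co} proved that almost every time is regular if $n=4$.

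It is natural to ask how large $\Sigma_g$ is for a typical $g$. For the elliptic obstacle problem Schaeffer \cite{Sc} conjectured that typical solutions have no singular points. This was proved by Monneau \cite{M} for $n=2$ and in \cite{FRS1} for $n\le4$. In the Stefan problem singularities cannot be avoided, since the ice may disappear, and the best one can hope for is that there are finitely many. To our knowledge this has been open in every dimension $n\ge2$. For $n\ge5$ it has also been open whether a typical solution is regular at almost every time.

The corresponding question for mean curvature flow has recently been answered. Angenent, Daskalopoulos and Sesum \cite{ADS} showed that the peanut, a degenerate neckpinch, is destroyed by perturbations along its unstable Hermite modes. Sun and Xue \cite{SX} and Sz\'ekelyhidi \cite{Sz} perturbed degenerate singularities into nondegenerate ones. Daniels-Holgate, Hershkovits and Sz\'ekelyhidi \cite{DHS} proved that generic flows in $\R^3$, and generic mean convex flows, have finitely many singularities.

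To say which singularities of \eqref{SP} are degenerate, we set
\[
Q_\rho=B_\rho\times(-\rho^2,0],\qquad M(w,\rho)=\Bigl(\frac1{|Q_\rho|}\int_{Q_\rho}w^2\Bigr)^{1/2},\qquad x=(y,x_n)\in\R^{n-1}\times\R .
\]

\begin{definition}\label{def:nondeg}
Let $X$ be a singular point, which we move to the origin, and let $p\in\cP$ be its blow-up.
\begin{enumerate}[\upshape(i)]
\item $X$ is {\bf thin} if $p$ has rank at least two. Then we put $\gamma=\frac32$ and consider the $n+1$ functions $\partial_1u,\dots,\partial_nu,\,u_t$.
\item $X$ is {\bf flat} if, after a rotation, $p=\frac12x_n^2$. Then we put $\gamma=\frac52$ and consider the same functions together with $y_i\partial_nu-x_n\partial_iu$, $1\le i\le n-1$.
\end{enumerate}
A function $w$ is {\bf stable} if $M(w,\rho)=O(\rho^\gamma)$ as $\rho\to0$. The point $X$ is {\bf degenerate} if some linear combination of the listed functions, with coefficients not all zero, is stable. Otherwise it is {\bf nondegenerate}.
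\end{definition}

We call a $\sigma$-finite Borel measure $\mu$ on $\cX$ \emph{admissible} if its null sets are preserved under translation by the elements of some dense linear subspace $\cY\subset\cX$. Every Gaussian measure with full support is admissible, with $\cY$ its Cameron--Martin space. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $n\ge2$ and let $\mu$ be admissible. For $\mu$-almost every $g\in\cX_+$, all singular points of $u_g$ are nondegenerate.
\end{theorem}

The second result holds for every $g$.

\begin{theorem}\label{thm:isolated}
A nondegenerate singular point is isolated in $\Sigma_g$.
\end{theorem}

Since $\Sigma_g$ is relatively closed and the ice decreases in time, the two theorems give an answer to the question above.

\begin{corollary}
For $\mu$-almost every $g\in\cX_+$, and hence for a dense set of $g$, every compact subset of $\operatorname{int}E\times(0,T)$ contains only finitely many singular points. If the ice lies in $\operatorname{int}E$ at time $t_1$, then for every $t_2<T$ the free boundary in $\{t_1\le t\le t_2\}$ is smooth outside a finite set.
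\end{corollary}

Genericity is meant in the sense of measure, as in \cite{FRS1}. We do not prove that the good set of $g$ is open.

The method comes from \cite{ADS}. As in that paper, we perturb along the low Hermite modes, we control the perturbation by time translates of the solution, and we show that the unstable modes keep dominating once they dominate. In \cite{ADS} a degree argument then finds parameters with a prescribed behavior. We need to show that a certain behavior is rare, and we use the area formula instead. The estimate in section \ref{sec:growth} is a three-annulus inequality in the tradition of Simon \cite{Si}.

\section{The solution near a singular point}\label{sec:known}

In this section we list the properties of $u$ that will be used. We write $w(\rho\,\cdot)$ for $w(\rho x,\rho^2t)$, and $d=(|x|^2+|t|)^{1/2}$.

\subsection{The outer scale}
Problem \eqref{SP} has a unique solution and obeys the comparison principle. The temperature is bounded, nonnegative, and caloric in $D$ \cite[Chapter 1]{F}. By \cite{CE} it has a local modulus of continuity in $\Omega\times(0,T)$ which depends only on its supremum. Thus $\theta$ vanishes on the ice, and $u_g,\theta_g$ depend continuously on $g$ in $C^0_{\rm loc}$. On compact subsets of $\operatorname{int}E\times(0,T)$, $D_x^2u_g$ is bounded locally uniformly in $g$.

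For $t>0$, \emph{every component of $D_t=\{u(\cdot,t)>0\}$ reaches $\partial\Omega$}. Indeed, $u$ is supercaloric over $\Omega\setminus E$, so $\Omega\setminus E\subset D_t$ by the strong maximum principle. A component that does not reach $\partial\Omega$ therefore lies in $E$. In it we would have $\Delta u=1+\theta>0$ with zero boundary values, which is impossible. The strong maximum principle now gives $\theta>0$ in $D$.

\subsection{The inner, parabolic scale}
We use three known results on \eqref{eq:obst}. Fix a cutoff function $\zeta(x)$ with small support which equals one near the origin, and let
\[
\|w\|_r^2=(4\pi r^2)^{-n/2}\int(\zeta w)^2(x,-r^2)\,e^{-|x|^2/4r^2}\,dx .
\]
\begin{enumerate}[\upshape(K1)]
\item \cite{C,B,LM} At a singular point $X$, $\rho^{-2}u(X+\rho\,\cdot)$ converges locally uniformly, as $\rho\to0$, to a unique $p\in\cP$.
\item \cite{B,FRS2} Let $X$ be singular, let $p$ be \emph{any} element of $\cP$, and put $w=u(X+\cdot)-p$. Monneau's formula says that $r^{-4}\|w\|_r^2$ is nondecreasing up to an exponentially small error. As $|w|$ is subcaloric, it follows that
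\begin{equation}\label{eq:monneau}
\rho^{-2}\sup_{Q_\rho}|w|\le C\bigl(r^{-2}\|w\|_r+r^2\bigr)
\end{equation}
for small $r$ and $\rho\le r/2$, locally uniformly in $(g,X)$.
\item \cite[Section 6]{FRS2} Let the origin be a flat point and put $v=u-\frac12x_n^2$. There is a $\lambda\in(2,3]$ such that $\|v\|_r\le Cr^\lambda$, and such that along a subsequence of any sequence $r\to0$ the functions $v(r\,\cdot)/\|v\|_r$ converge in $L^2_{\rm loc}(\R^n\times(-\infty,0])$ to a nonzero, parabolically $\lambda$-homogeneous solution $q$ of the Signorini problem. That is, $\cH q\ge0$, $\cH q$ is supported in $\{x_n=0,\ q=0\}$, and $q\ge0$ on $\{x_n=0\}$.
\end{enumerate}

\subsection{Flat points}
Let $\cQ_m$ be the compact set of functions on $\{t\le0\}$ of the form
\[
q=|x_n|P_\pm(y,t)+c_\pm|x_n|^3\qquad\text{for }\pm x_n\ge0,
\]
which are caloric for $x_n\ne0$, where $P_\pm$ are parabolically homogeneous polynomials of degree two, and
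\begin{equation}\label{eq:Qm}
\sup_{Q_1}|q|\le m,\qquad P_++P_-\le t/m .
\end{equation}
The next proposition is close to results in \cite{FRS2}. We prove it in Appendix \ref{app}.

\begin{proposition}\label{prop:flat}
Let the origin be a singular point.
\begin{enumerate}[\upshape(a)]
\item There is a $c>0$ with $\sup_{Q_\rho}\theta\ge c\rho$ for all small $\rho$.
\item If the point is flat, then $v=u-\frac12x_n^2$ satisfies $|v|\le Cd^3$ in a full neighborhood of the origin. Moreover, there is an $m$ such that, along a subsequence of any sequence $r\to0$, the functions $v_r=r^{-3}v(r\,\cdot)$ converge locally uniformly on $\{t\le0\}$ to some $q\in\cQ_m$ with $q_t\ge|x_n|/m$.
\end{enumerate}
\end{proposition}

To extend bounds from $t\le0$ to $t>0$ we will use the functions
\begin{equation}\label{eq:forward}
\bigl(|x|^2+2(n+1)t+s^2\bigr)^{\alpha/2},\qquad 0<\alpha\le3,
\end{equation}
which are supercaloric for $t>0$.

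\section{Set up and outline of the proof of Theorem \ref{thm:main}}

\subsection{Models and frames}
A \emph{thin model} is a polynomial $p\in\cP$ of rank at least two, and for it we let $L=\{p=0\}$. A \emph{flat model} is an integer $m$, and for it we let $L=\{x_n=0\}$. The exponent $\gamma$ is $\frac32$ or $\frac52$, as before. A solution $u$ of \eqref{eq:obst} is \emph{$\eta$-close to the model below scale $r$} if, for every $\rho\le r$, on $Q_\rho$
\[
|u-p|\le\eta\rho^2,\qquad\text{respectively}\qquad |u-\tfrac12x_n^2-q|\le\eta\rho^3\ \text{ for some }q=q_\rho\in\cQ_m .
\]

The \emph{frame} of a thin point is $N=X\in\cN=\R^{n+1}$, and we put $\Phi_N(x,t)=X+(x,t)$. The frame of a flat point with blow-up $\frac12(x\cdot e)^2$ is $N=(X,e)\in\cN=\R^{n+1}\times\mathbb S^{n-1}$. In this case $\Phi_N(x,t)=X+(R_ex,t)$, where $R_e$ is a rotation with $R_ee_n=e$, chosen smoothly in a local chart. Put $k=\dim\cN$, so that $k=n+1$ or $k=2n$.

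For $\xi\in T_N\cN$, let $Z_\xi$ be the derivative of $u\circ\Phi_N$ in the direction $\xi$. \emph{A point is degenerate if and only if $Z_\xi$ is stable for some $\xi\ne0$.} In the flat case $Z_\xi$ may also contain the terms $y_i\partial_jv-y_j\partial_iv$ with $i,j<n$. These are stable, by Proposition \ref{prop:flat} and Caccioppoli's inequality for the subcaloric function $|v|$.

\subsection{Evolution of the difference}
Let $u^1,u^2$ solve \eqref{eq:obst}. We call a continuous function $w$ \emph{adapted} to $(u^1,u^2)$ if
\begin{itemize}
\item $w$ is caloric where both $u^1$ and $u^2$ are positive;
\item $w^+$ is subcaloric and vanishes on $\{u^1=0\}$;
\item $w^-$ is subcaloric and vanishes on $\{u^2=0\}$.
\end{itemize}
The difference $u^1-u^2$ is adapted. Every continuous function which is caloric in $\{u>0\}$ and vanishes on the ice is adapted to $(u,u)$.

At small scales adapted functions approach solutions of the \emph{limit equation}. In the thin case this is the heat equation on $\R^n$. In the flat case it is the heat equation on each side of $L$, with zero values on $L$. By Liouville's theorem, after odd reflection in the flat case, the solutions on $\{t<0\}$ with $M(w,R)\le CR^\gamma$ for $R\ge1$ are
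\begin{equation}\label{eq:modes}
\ell(x)\quad\text{(thin)},\qquad\qquad x_n\ell_1(y)+|x_n|\,\ell_2(y)\quad\text{(flat)},
\end{equation}
with $\ell,\ell_1,\ell_2$ affine. We call these the \emph{unstable modes}. They are spanned by the Hermite eigenfunctions of $\Delta-\frac x2\cdot\nabla$ of degree less than $\gamma$. In both cases they form a space of dimension $k$.

\subsection{Outline}
Take two singular points of the same kind, belonging to two different solutions, and subtract the solutions in their frames. The difference is stable. Section \ref{sec:growth} shows that the unstable modes of a stable function cannot dominate at any scale. Section \ref{sec:excite} finds $k$ perturbations of $g$ whose unstable modes do dominate. Such a perturbation must then be compensated by a motion of the frame. In section \ref{sec:proof} we conclude that the $k$ parameters are a Lipschitz function of the frame, and that degenerate points are critical points of this function. Theorem \ref{thm:isolated} is proved in section \ref{sec:isolated}.

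\section{The growth of the unstable modes}\label{sec:growth}

The goal in this section is the following estimate.

\begin{proposition}\label{prop:growth}
For every model there are positive constants $\eta,r_*,C_0$ with the following property. Let $u^1,u^2$ be $\eta$-close to the model below scale $r\le r_*$, and let $w$ be bounded and adapted to them on $Q_r$. Then
\begin{equation}\label{eq:three}
\rho^{-\gamma}M(w,\rho)\le C_0\bigl(s^{-\gamma}M(w,s)+r^{-\gamma}M(w,r)\bigr)\qquad\text{for }0<s\le\rho\le r .
\end{equation}
If $w$ is stable, then
\begin{equation}\label{eq:stable}
M(w,\rho)\le C_0(\rho/r)^\gamma M(w,r)\qquad\text{for }0<\rho\le r .
\end{equation}
\end{proposition}

We first justify the limit equation.

\begin{lemma}\label{lem:compact}
Let $u^1_j,u^2_j$ be $\eta_j$-close to a fixed model below scale $r_j$, where $\eta_j$, $r_j$ and $\rho_j/r_j$ tend to zero. Let $w_j$ be adapted to them, and suppose that $w_j(\rho_j\cdot)$ is bounded in $L^2_{\rm loc}(\R^n\times(t_*,0])$, where $-\infty\le t_*<0$. Then a subsequence converges in this space to a solution of the limit equation.
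\end{lemma}

\begin{proof}
Since $|w_j|$ is subcaloric, the rescaled functions are locally uniformly bounded. On compact sets the rescaled ice lies in arbitrarily small neighborhoods of $L$. Hence a subsequence converges locally uniformly off $L$, and so in $L^2_{\rm loc}$. The limit is caloric off $L$. In the thin case $L$ has codimension at least two, and it is removable for bounded caloric functions.

Consider the flat case. Let $\tilde u$ denote $\rho_j^{-2}u_j^1(\rho_j\cdot)$, and write $\rho=\rho_j$. On a given large cylinder we have, along a subsequence,
\[
\tilde u=\tfrac12x_n^2+\rho\,(q+o(1)),\qquad q\in\cQ_m .
\]
Fix $(y_0,t_0)$ with $t_*<t_0<0$. At this point let $\beta=-\frac12(P_++P_-)$, which is positive by \eqref{eq:Qm}, and let $\sigma=-\frac\rho2(P_+-P_-)$. In a small fixed neighborhood of $(y_0,0,t_0)$,
\[
\tilde u\le\tfrac12(x_n-\sigma)^2+\rho\bigl(-\tfrac\beta2|x_n|+o(1)\bigr).
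\]
For $(y_1,t_1)$ near $(y_0,t_0)$ and $t\le t_1$ consider
\[
b=(\tfrac12-n\rho)(x_n-\sigma)^2+\rho\,\bigl(|y-y_1|^2+t_1-t\bigr).
\]
Then $b\ge0$ and $\cH b=-1+\rho$. Moreover,
\[
b-\tilde u\ge\rho\bigl(|y-y_1|^2+t_1-t+\tfrac\beta2|x_n|-nx_n^2-o(1)\bigr).
\]
For large $j$ this is positive on the parabolic boundary of a small backward cylinder of fixed radius at $(y_1,0,t_1)$. By comparison, $\tilde u(y_1,\sigma,t_1)=0$.

Thus the ice contains a piece of fixed size of the hyperplane $\{x_n=\sigma\}$. The bounded subcaloric function $w_j^+(\rho\,\cdot)$ vanishes on it, and so is at most $C|x_n-\sigma|$ near $(y_0,0,t_0)$. The same argument applies to $w_j^-$ and $u_j^2$. Since $\sigma\to0$, the limit vanishes continuously on $L$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:growth}]
We prove both statements together. For \eqref{eq:stable} we set $s=0$ and omit the term containing $s$. If the statement fails, there are $\eta_j,r_j\to0$, functions $w_j$ and scales $s_j$ such that
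\[
\Lambda_j:=\sup_{s_j<\rho\le r_j}\rho^{-\gamma}M(w_j,\rho)>j\bigl(s_j^{-\gamma}M(w_j,s_j)+r_j^{-\gamma}M(w_j,r_j)\bigr).
\]
In both cases $\Lambda_j<\infty$. Choose $\rho_j$ at which at least half of the supremum is attained. Since $M(w,\rho)\le(r/\rho)^{(n+2)/2}M(w,r)$, we have $\rho_j/r_j\to0$. The functions $\tilde w_j=w_j(\rho_j\cdot)/(\Lambda_j\rho_j^\gamma)$ satisfy
\[
M(\tilde w_j,1)\ge\tfrac12,\qquad M(\tilde w_j,R)\le R^\gamma\quad\text{for }s_j/\rho_j<R\le r_j/\rho_j .
\]
By Lemma \ref{lem:compact} a subsequence converges to a nonzero unstable mode $w$. We may assume $s_j/\rho_j\to R_1\in[0,1]$. If $R_1>0$, then $M(w,R_1)=0$. If $R_1=0$, then $M(w,R)\le R^\gamma$ for all $R>0$. Neither is possible for a nonzero function of the form \eqref{eq:modes}.
\end{proof}

\section{Boundary data exciting the unstable modes}\label{sec:excite}

For $\varphi\in\cX$, let $W_g[\varphi]$ be the bounded function which is continuous, caloric in $D$, zero on the ice and at $t=0$, and equal to $\int_0^t\varphi\,ds$ on $\partial\Omega$. It is unique by the maximum principle, and $|W_g[\varphi]|\le t\sup|\varphi|$. Its existence is part of Lemma \ref{lem:lin}. In this section we prove the following.

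\begin{proposition}\label{prop:excite}
Let $N$ be the frame of a singular point of $u_g$, let $\cY\subset\cX$ be a dense subspace, and let $C_0,r>0$. There are $\varphi_1,\dots,\varphi_k\in\cY$ and $0<\rho_0<r_0\le r$ such that, for every nonzero $a\in\R^k$, the function $W=W_g[\sum a_i\varphi_i]\circ\Phi_N$ satisfies
\begin{equation}\label{eq:excite}
M(W,\rho_0)>C_0(\rho_0/r_0)^\gamma M(W,r_0).
\end{equation}
\end{proposition}

\subsection{Time translates as barriers}

\begin{lemma}\label{lem:lin}
Suppose that $g_j,g_j'\to g$ in $\cX_+$, that $\varepsilon_j\downarrow0$, and that $(g_j'-g_j)/\varepsilon_j\to\varphi$ uniformly. Then
\[
w_j=(u_{g_j'}-u_{g_j})/\varepsilon_j\longrightarrow W_g[\varphi]
\]
locally uniformly in $\Omega\times(0,T)$. Moreover, $W_g[\varphi]$ depends continuously on $g$ in this topology.
\end{lemma}

\begin{proof}
Since $g$ has a positive minimum, there is a $C$ such that the initial and boundary values of $u_{g_j}(\cdot,\cdot+C\varepsilon_j)$ dominate those of $u_{g_j'}$. The same holds with $g_j$ and $g_j'$ exchanged. By comparison,
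\[
u_{g_j'}(x,t)\le u_{g_j}(x,t+C\varepsilon_j),\qquad u_{g_j}(x,t)\le u_{g_j'}(x,t+C\varepsilon_j).
\]
The temperatures converge locally uniformly, so $|w_j|\le C\theta_g+o(1)$ on compact sets. Also $|w_j|$ is subcaloric, which gives $|w_j|\le Ct$. Finally, $w_j$ is caloric over $\Omega\setminus E$, and for large $j$ on any given compact subset of $D$. Hence a subsequence converges locally uniformly, and the limit has all the properties that define $W_g[\varphi]$. By uniqueness the whole sequence converges. For the last assertion, approximate $W_{g_j}[\varphi]$ by a difference quotient at $g_j$ and apply the first one.
\end{proof}

\subsection{Prescribing a time slice}

\begin{lemma}\label{lem:dense}
Let $0<t_1<T$. The functions $W_g[\psi_t](\cdot,t_1)$, with $\psi\in C_c^\infty(\partial\Omega\times(0,t_1))$, are dense in $L^2(D_{t_1})$.
\end{lemma}

\begin{proof}
This is the usual duality argument for approximate controllability. Let $G$ be the heat Green function of the open set $D$ \cite{W}. Extend $\psi$ to a smooth function $\Psi$ with compact support in $(\overline\Omega\setminus E)\times(0,t_1)$. The potential $G(\cH\Psi)$ is dominated by the supersolution $\min(Ct,C'\theta)$, so it vanishes continuously on the free boundary. Therefore $W_g[\psi_t]=\Psi-G(\cH\Psi)$.

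Suppose that $F\in L^2(D_{t_1})$ is orthogonal to all the functions in the statement, and put
\[
V(x',s)=\int G(x,t_1;x',s)F(x)\,dx\qquad\text{for }s<t_1 .
\]
Then $V$ solves the backward heat equation in $D$ and vanishes on $\partial\Omega$. It tends to $F$ in $L^2_{\rm loc}(D_{t_1})$ as $s\uparrow t_1$. For every $\psi$,
\[
0=\iint V\,\cH\Psi=\int_0^{t_1}\!\!\int_{\partial\Omega}\psi\,\partial_\nu V .
\]
Hence $\partial_\nu V=0$ on $\partial\Omega$, and the extension of $V$ by zero across $\partial\Omega$ is still a solution. Solutions are analytic in space, and every component of $D_s$ reaches $\partial\Omega$. Thus $V=0$, and so $F=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:excite}]
We work in the frame $N$. For $F\in C_c^\infty(\R^n\setminus L)$, let $U_F$ solve the limit equation with $U_F(\cdot,-1)=F$. The Taylor coefficients of $U_F$ at the origin of order less than $\gamma$, taken on both sides of $L$ in the flat case, are the integrals of $Fe^{-|x|^2/4}$ against a basis of the modes \eqref{eq:modes}. These are $k$ independent functionals. Choose $F_1,\dots,F_k$ dual to them. For $F=\sum a_iF_i$ and small $\delta$ we have
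\[
M(U_F,\delta)\ge c\,\delta^{\gamma-1/2}|a|,\qquad M(U_F,1)\le C|a| .
\]
So we can fix $\delta\in(0,1)$ such that
\begin{equation}\label{eq:model}
M(U_F,\delta)>2C_0\delta^\gamma M(U_F,1)\qquad\text{for all }a\ne0 .
\end{equation}

Let $r_j\to0$. For large $j$, the support of $F_i(\cdot/r_j)$ lies in the water at time $-r_j^2$. Lemma \ref{lem:dense} gives $\varphi_{i,j}\in\cX$ such that the functions $W_{i,j}=(W_g[\varphi_{i,j}]\circ\Phi_N)(r_j\cdot)$ vanish on the rescaled wall for $t\ge-1$. If we extend them by zero, we can also arrange that $W_{i,j}(\cdot,-1)\to F_i$ in $L^2(\R^n)$. As $|W_{i,j}|$ is subcaloric,
\[
|W_{i,j}(\cdot,t)|\le e^{(t+1)\Delta}|W_{i,j}(\cdot,-1)|\qquad\text{for }t>-1 .
\]
By (K1) and Proposition \ref{prop:flat} we may apply Lemma \ref{lem:compact} with $t_*=-1$. Every limit solves the limit equation and is dominated by $e^{(t+1)\Delta}|F_i|$. It has initial value $F_i$, because the $W_{i,j}$ are caloric away from $L$. So the limit is $U_{F_i}$, and the domination gives convergence in $L^2(Q_1)$.

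By \eqref{eq:model}, inequality \eqref{eq:excite} holds for large $j$, with $r_0=r_j$ and $\rho_0=\delta r_j$. It persists when we replace the $\varphi_{i,j}$ by nearby elements of $\cY$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Given a model, let $\eta,r_*,C_0$ be as in Proposition \ref{prop:growth}, and let $r\le r_*$. The associated \emph{class} $S$ is the Borel set of all $(g,N)\in\cX_+\times\cN$ such that
\begin{itemize}
\item $N$ is the frame of a singular point of $u_g$ of the same kind as the model;
\item $\Phi_N(Q_{2r})\subset\operatorname{int}E\times(0,T)$;
\item $u_g\circ\Phi_N$ is $\eta$-close to the model below scale $r$.
\end{itemize}
Countably many classes cover all singular points of all solutions. For flat points this follows from Proposition \ref{prop:flat}, with $m$ and $1/r$ ranging over the integers. For a thin point $(g,X)$ with blow-up $p$, choose $r$ so that the right side of \eqref{eq:monneau} is small. It remains small near $(g,X)$. So one class with model $p$ contains all singular points in a neighborhood of $(g,X)$, and the claim follows since $\cX\times\cN$ is second countable.

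If $(g,N),(g',N')\in S$, then
\begin{equation}\label{eq:w}
w=u_{g'}\circ\Phi_{N'}-u_g\circ\Phi_N
\end{equation}
is adapted. It is $O(d^2)$ in the thin case and $O(d^3)$ in the flat case. Hence it is stable, and it satisfies \eqref{eq:stable} with any $r_0\le r$ in place of $r$.

\begin{proposition}\label{prop:sard}
Every $(g_0,N_0)\in S$ has a neighborhood $\mathcal U$ for which there are $\varphi_1,\dots,\varphi_k\in\cY$ with the following property. Let $\mathcal B$ be the set of $g$ for which some $(g,N)\in S\cap\mathcal U$ is degenerate. Then for every $g\in\cX$ the set $\{a\in\R^k: g+a\cdot\varphi\in\mathcal B\}$ has Lebesgue measure zero.
\end{proposition}

\begin{proof}
Take $\varphi_i,\rho_0,r_0$ from Proposition \ref{prop:excite} at $(g_0,N_0)$. By Lemma \ref{lem:lin}, inequality \eqref{eq:excite} holds for all $(g,N)$ in a neighborhood $\mathcal U$ and all $a\neq0$. In view of \eqref{eq:stable},
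\begin{equation}\label{eq:notstable}
W_g[a\cdot\varphi]\circ\Phi_N\ \text{ is not stable, for }(g,N)\in S\cap\mathcal U\text{ and }a\ne0 .
\end{equation}

\emph{Step 1.} After shrinking $\mathcal U$, there is a $C$ such that
\begin{equation}\label{eq:lip}
|a|\le C|N'-N|\qquad\text{whenever }(g,N),\,(g+a\cdot\varphi,N')\in S\cap\mathcal U .
\end{equation}
Otherwise there are such pairs, both converging to $(g_0,N_0)$, with $|N_j'-N_j|=o(|a_j|)$. The $\varphi_i$ are independent, so $a_j\to0$, and we may assume $a_j/|a_j|\to a$. Let $w_j$ be the differences \eqref{eq:w}. The solutions are uniformly Lipschitz near the singular point, so Lemma \ref{lem:lin} gives
\[
w_j/|a_j|\to W_{g_0}[a\cdot\varphi]\circ\Phi_{N_0}\qquad\text{uniformly on }Q_{r_0}.
\]
Each $w_j$ satisfies \eqref{eq:stable}, and hence so does the limit. This contradicts \eqref{eq:excite}.

\emph{Step 2.} Fix $g\in\cX$. Let $A$ be the set of $N$ such that $(g+a\cdot\varphi,N)\in S\cap\mathcal U$ for some $a$. By \eqref{eq:lip}, $a=\mathcal F(N)$ is a well defined Lipschitz function on $A$. In a chart we extend it to a Lipschitz map $\R^k\to\R^k$. Let $N\in A$ be a point of density of $A$ at which $\mathcal F$ is differentiable, and put $\bar g=g+\mathcal F(N)\cdot\varphi$. We claim that if $(\bar g,N)$ is degenerate, then $D\mathcal F(N)$ is singular.

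Let $\xi\ne0$ be such that $Z_\xi$ is stable. By density there are $N_j\in A$ and $\varepsilon_j\downarrow0$ with $(N_j-N)/\varepsilon_j\to\xi$. Put $a=D\mathcal F(N)\xi$. Let $w_j$ be the difference \eqref{eq:w} formed from $(\bar g,N)$ and $(g+\mathcal F(N_j)\cdot\varphi,N_j)$. Lemma \ref{lem:lin} and the $C^1$ regularity of $u_{\bar g}$ give
\[
w_j/\varepsilon_j\to W_{\bar g}[a\cdot\varphi]\circ\Phi_N+Z_\xi\qquad\text{uniformly on }Q_{r_0}.
\]
The limit satisfies \eqref{eq:stable}, so it is stable. Since $Z_\xi$ is stable, \eqref{eq:notstable} forces $a=0$. This proves the claim.

Almost every point of $A$ is a point of density and of differentiability. Lipschitz maps of $\R^k$ preserve null sets, and by the area formula their critical values form a null set. Hence the image under $\mathcal F$ of the degenerate points is null.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
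Countably many of the sets $S\cap\mathcal U$ cover all singular points. It therefore suffices to show that $\mu(\mathcal B)=0$ for each of them. Degeneracy is a Borel condition on $(g,N)$, so $\mathcal B$ is analytic and hence universally measurable. By Fubini's theorem and Proposition \ref{prop:sard},
\[
\int_{\R^k}\mu(\mathcal B-a\cdot\varphi)\,da=0 .
\]
Thus some translate of $\mathcal B$ by an element of $\cY$ is $\mu$-null. Since $\mu$ is admissible, $\mu(\mathcal B)=0$.
\end{proof}

\section{Proof of Theorem \ref{thm:isolated}}\label{sec:isolated}

Let the origin be a nondegenerate singular point of $u$. Assume, for a contradiction, that $X_j=(x_j,t_j)\neq0$ are singular points with $X_j\to0$.

\subsection{Case of thin points}
As in section \ref{sec:proof}, the origin and all $X_j$ with large $j$ belong to one class. So $w_j=u(X_j+\cdot)-u$ satisfies \eqref{eq:stable}. Along a subsequence, $X_j/|X_j|\to\xi$ in $\R^{n+1}$ and $w_j/|X_j|\to Z_\xi$. Then $Z_\xi$ is stable, which is a contradiction.

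\subsection{Case of flat points}
Now the $X_j$ may be thin, and they may occur after the singular time, so a different argument is needed. Let $p=\frac12x_n^2$ and $L=\{x_n=0\}$. A \emph{Killing derivative} is a function $K=V\cdot\nabla u$, where $V$ is an infinitesimal rigid motion of $\R^n$. It is caloric in the water and vanishes on the ice. The next lemma rests on Caffarelli's directional monotonicity argument.

\begin{lemma}\label{lem:killing}
Let $Y_j\to0$ be singular points and let $\rho_j\to0$. Suppose that $\tilde u_j=\rho_j^{-2}u(Y_j+\rho_j\cdot)\to p$ uniformly on $Q_1$. Let $K_j$ be Killing derivatives such that $K_j(Y_j+\rho_j\cdot)$ is uniformly bounded on $Q_1$ and converges locally uniformly on $Q_1\setminus L$. Then the limit is not positive everywhere on $Q_1\setminus L$.
\end{lemma}

\begin{proof}
Suppose it is, and put $h_j=(K_j-\theta/j)(Y_j+\rho_j\cdot)$. The negative part $h_j^-$ is subcaloric and tends to zero in $L^1(Q_1)$. Hence it tends to zero uniformly on $Q_{3/4}$. For a point $(x_0,t_0)\in Q_{1/4}$ with $\tilde u_j(x_0,t_0)>0$, consider
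\[
h_j+\delta\bigl(|x-x_0|^2+t_0-t-(2n+1)\tilde u_j\bigr)\qquad\text{in }(x_0,t_0)+Q_{1/4}.
\]
This function is caloric in the water and nonnegative on the ice. Fix $\sigma$ with $(2n+1)\sigma^2<\frac1{32}$. On the part of the parabolic boundary where $|x_n|\le\sigma$, it is at least $\delta/32-o(1)$. Where $|x_n|\ge\sigma$ we have $h_j\ge c>0$, so it is positive there if $\delta$ is small. By the maximum principle $h_j\ge0$ in $Q_{1/4}$ for large $j$.

Fix such a $j$, and let $p_j$ be the blow-up at $Y_j$. We have $K_j\ge\theta/j\ge0$ in a backward cylinder at $Y_j$. As $\rho\to0$, the functions $\rho^{-1}K_j(Y_j+\rho\,\cdot)$ converge uniformly on $Q_1$ to a directional derivative of $p_j$. This is a nonnegative linear function, so it is zero. Hence $\theta=o(\rho)$ on $Y_j+Q_\rho$, contrary to Proposition \ref{prop:flat}(a).
\end{proof}

Let $r_j=d(X_j)$, $v=u-p$ and $v_r=r^{-3}v(r\,\cdot)$. We pass to subsequences without further comment.

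\smallskip
\emph{Step 1: the blow-up for all times.} The function $v_r$ is supercaloric, and it is caloric in the rescaled water. It satisfies $v_r\ge-x_n^2/2r$, with equality on the rescaled ice, and $|v_r|\le Cd^3$. Since $v_r\ge0$ on $L$, the boundary Lipschitz estimate gives $v_r\ge-C_R|x_n|$ on $\{d\le R\}$. Therefore
\begin{equation}\label{eq:strip}
|x_n|\le2C_R\,r\qquad\text{on the rescaled ice in }\{d\le R\}.
\end{equation}
Thus $v_{r_j}\to q$ in $L^2_{\rm loc}(\R^{n+1})$, and smoothly off $L$. For $t\le0$ the limit is as in Proposition \ref{prop:flat}. In each half space $q_t$ is nonnegative and caloric, so the bound $q_t\ge|x_n|/m$ extends to $t>0$.

We claim that $q$ is homogeneous of degree three for all $t$. Fix $\lambda>0$. By \eqref{eq:strip}, in $\{d\le R\}$ we have $v_{r_j}-v_{\lambda r_j}\le Cr_j$ on the ice of $v_{r_j}$. Off that ice the difference is subcaloric. So $(v_{r_j}-v_{\lambda r_j}-Cr_j)^+$ is subcaloric, and the same holds with the two functions exchanged. In the limit, $|q-\lambda^{-3}q(\lambda\,\cdot)|$ is subcaloric. It has cubic growth and vanishes for $t\le0$, so it vanishes identically.

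\smallskip
\emph{Step 2: the position of $X_j$.} By \eqref{eq:strip} we may assume that
\[
(x_j/r_j,\ t_j/r_j^2)\to\hat X=(\hat y,0,\hat t),\qquad d(\hat X)=1,\qquad x_{j,n}/r_j^2\to\beta\in\R .
\]
The function
\[
u(X_j+\cdot)-p=v(X_j+\cdot)+x_{j,n}x_n+\tfrac12x_{j,n}^2
\]
is bounded by $C(d+r_j)^3$. Since $X_j$ is singular, \eqref{eq:monneau} with $r=r_j$ yields
\begin{equation}\label{eq:Xj}
|u(X_j+\cdot)-p|\le Cr_js^2\qquad\text{on }Q_s,\quad s\le r_j/2 .
\end{equation}
Hence $\tilde q=q(\hat X+\cdot)+\beta x_n$ satisfies $|\tilde q|\le C\rho^2$ on $Q_\rho\setminus L$ for $\rho\le\frac12$. If $\hat t<0$, this forces $P_++P_-=0$ at $(\hat y,\hat t)$, contrary to \eqref{eq:Qm}. So $\hat t\ge0$.

\smallskip
\emph{Step 3: the case $\hat t>0$.} Put $K_j=-r_j^{-2}\,\hat y\cdot\nabla_yu-2\beta r_j^{-1}\partial_nu$. Off $L$,
\[
K_j(X_j+r_j\cdot)\to K=-\hat y\cdot\nabla_y\tilde q-2\beta x_n .
\]
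We also have $|K_j(X_j+r_j\cdot)|\le C\rho$ on $Q_\rho$ for $\rho\le\frac18$. For the second term of $K_j$ this follows from the bound on $D^2_xu$. For the first it follows from \eqref{eq:Xj}, Caccioppoli's inequality, and the fact that $|\hat y\cdot\nabla_yu|$ is subcaloric.

Euler's identity for $q$, written at the point $\hat X+(x,t)$, reads
\[
K=2(\hat t+t)\,\tilde q_t-3\tilde q+x\cdot\nabla\tilde q .
\]
By interior estimates, the last two terms are $O(\rho^2)$ on the $\rho$-dilate of any compact subset of $Q_1\setminus L$. Since $\tilde q_t\ge|x_n|/m$, we get
\[
\rho^{-1}K(\rho\,\cdot)\ge2\hat t\,|x_n|/m-o(1)\qquad\text{as }\rho\to0,
\]
locally uniformly in $Q_1\setminus L$. Let $\rho_i\to0$, and choose $j=j(i)$ tending to infinity fast enough. Then the functions $\rho_i^{-1}K_j(X_j+\rho_ir_j\cdot)$ are bounded on $Q_1$, and a subsequence converges off $L$ to a positive limit. By \eqref{eq:Xj}, Lemma \ref{lem:killing} applies at the scales $\rho_ir_j$, and we have a contradiction.

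\smallskip
\emph{Step 4: the case $\hat t=0$.} Now $\hat y\ne0$, and here we use nondegeneracy. Let $\cK$ be the span of the functions in Definition \ref{def:nondeg}(ii) other than $u_t$. It has dimension $2n-1$ and contains no nonzero stable function. Fix $r$ so small that Proposition \ref{prop:growth} applies, and use $M(\cdot,r)$ as the norm on $\cK$.

Given $\Lambda$, every unit vector $K\in\cK$ has a scale $\rho$ with $\rho^{-\gamma}M(K,\rho)>\Lambda$, and finitely many scales suffice for the whole unit sphere. By \eqref{eq:three}, $s^{-\gamma}M(K,s)\to\infty$ as $s\to0$, uniformly on the unit sphere. Using \eqref{eq:three} again, we obtain for large $j$
\begin{equation}\label{eq:doubling}
M(K,\rho)\le2C_0(\rho/r_j)^\gamma M(K,r_j)\qquad\text{for all }K\in\cK,\ r_j\le\rho\le r .
\end{equation}
Take bases of $\cK$ that are orthonormal for $M(\cdot,r_j)$, and rescale them by $r_j$. By \eqref{eq:doubling} and Lemma \ref{lem:compact} they converge to an orthonormal basis of a $(2n-1)$-dimensional space $\cK_\infty$ of unstable modes. The barriers \eqref{eq:forward} show that the rescaled functions are locally bounded for $t>0$ as well. So, off $L$, the convergence is locally uniform across $t=0$.

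The rescalings of $\partial_nu$ and $y_i\partial_nu-x_n\partial_iu$ show that $\cK_\infty$ contains every $x_n\ell_1(y)$. Hence the affine functions $\ell$ with $|x_n|\ell(y)\in\cK_\infty$ form a space $\mathcal A$ of dimension $n-1$. Suppose some $\ell\in\mathcal A$ has $\ell(0)>0$. Then Lemma \ref{lem:killing}, with $Y_j=0$ and $\rho_j=\delta r_j$ for a small $\delta$, gives a contradiction. So all elements of $\mathcal A$ vanish at $0$, and by dimension $\mathcal A$ consists of all linear functions. In particular some $\ell\in\mathcal A$ has $\ell(\hat y)>0$. This contradicts Lemma \ref{lem:killing} with $Y_j=X_j$ and $\rho_j=\delta r_j$. The proof of Theorem \ref{thm:isolated} is complete. \qed

\appendix
\section{Proof of Proposition \ref{prop:flat}}\label{app}

\subsection{The homogeneity is three}
The test function argument below is that of Franceschini and Savin \cite{FS} for the elliptic thin obstacle problem. Let $q$ and $\lambda\in(2,3]$ be as in (K3). At $t=-1$ we have
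\[
\bigl(\Delta-\tfrac x2\cdot\nabla+\tfrac\lambda2\bigr)q=-\nu,
\]
where $\nu\ge0$ is a measure on $\{x_n=0\}$. Let $U(z)=-H_\lambda(z/2)$, where $H_\lambda$ is the Hermite function. Then $U''-\frac z2U'+\frac\lambda2U=0$, and $U$ grows polynomially as $z\to+\infty$. The formulas
\[
H_\lambda(0)=\frac{2^\lambda\sqrt\pi}{\Gamma(\frac{1-\lambda}2)},\qquad H_\lambda'(0)=\frac{2^\lambda\lambda\sqrt\pi}{\Gamma(1-\frac\lambda2)}
\]
give $U(0)\ge0$ and $U'(0)>0$. Testing the equation with $U(|x_n|)e^{-|x|^2/4}$, we find
\[
U(0)\int e^{-|y|^2/4}\,d\nu+2U'(0)\int q(y,0,-1)\,e^{-|y|^2/4}\,dy=0 .
\]
Both terms are nonnegative, so $q=0$ on $\{x_n=0\}$. By odd reflection, $q$ is a caloric polynomial on each side. Since $q\ne0$, we get $\lambda=3$.

Thus $q=|x_n|P_\pm+c_\pm|x_n|^3$, and $\nu\ge0$ means that $P_++P_-\le0$ for $t\le0$. As $|v|$ is subcaloric and $\|v\|_r\le Cr^3$, we have $|v|\le Cd^3$ for $t\le0$. By \eqref{eq:forward} the same holds for $t>0$. Every limit of $v_r$ is a multiple of such a $q$, with a bounded nonnegative factor. The convergence is locally uniform off $\{x_n=0\}$. It is also uniform near this hyperplane, by the mean value inequality for $|v_r|$, because $|q|\le C|x_n|$ on compact sets.

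\subsection{Lower bounds for the temperature}
We work in $\{t\le0,\ d<d_0\}$ with $d_0$ small, and use $|\cH d^\alpha|\le C_nd^{\alpha-2}$ for $0<\alpha\le2$.

At a flat point the water contains $\{x_n\ge C_1d^{3/2},\ d>0\}$ for some $C_1$. For large $A$ the function
\[
b=x_n+Ax_n^{5/4}-d^{5/4}
\]
is subcaloric in $\{x_n>0\}$. It is nonpositive where $x_n=C_1d^{3/2}$. Since $\theta>0$ in the water, the maximum principle gives $\theta\ge cb$ in that region. The same holds on the other side. This proves (a) at flat points, and it shows that every limit $q$ of $v_r$ has $q_t\ge c|x_n|$. Hence $P_++P_-\le2ct$ for $t\le0$, which completes the proof of (b).

At a thin point choose coordinates with $p\ge c|x'|^2$, where $x'=(x_1,x_2)$. By (K1), for any $\varepsilon>0$ the water contains $\{|x'|\ge\varepsilon d,\ d>0\}$ if $d_0$ is small. We have $\Delta|x'|^{1/2}\ge\frac14d^{-3/2}$. So, for small $\varepsilon$, the function $b=|x'|^{1/2}-(\varepsilon d)^{1/2}$ is subcaloric in this region, and it vanishes where $|x'|=\varepsilon d$. Therefore $\theta\ge cb$, and $\sup_{Q_\rho}\theta\ge c\rho^{1/2}$. This proves (a). \qed

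\end{document}
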